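# The stable part of the Langlands–Kottwitz–Scholze formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scholze expressed traces of Weil–Hecke operators on PEL Shimura varieties of arbitrary level at $p$ through a geometrically defined test function $\phi_{\tau,h}$, which he did not compute. For all of his Shimura data and all odd $p$, we prove that the stable base change transfer of $\phi_{\tau,h}$ is $z_\tau*h$, for an explicit element $z_\tau$ of the Bernstein center. This is the Scholze–Shin conjecture for the principal endoscopic group, with Fargues–Scholze parameters. It makes the stable part of Scholze's formula explicit. The main step is a local proof of the stable form of Shin's averaging formula, with Weil group action, for every quasi-split $p$-adic group.

## 1. Introduction

Fix $\ell\ne p$ and an isomorphism $\Lambda:=\overline{\mathbb Q}_\ell\cong\mathbb C$. Take global PEL data of type A or C as in [S, §5], with group $\mathbf G$. Then $G=\mathbf G_{\mathbb Q_p}$ is quasi-split, possibly ramified. Let $E$ be the local reflex field, $d$ the dimension of the Shimura variety, and $\mu$ its cocharacter in Kottwitz's normalization.

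Let $\tau\in W_E$ induce the geometric Frobenius of $\mathbb F_{p^r}$, with $r\ge1$, and let $h\in C_c^\infty(\mathbf G(\mathbb Z_p))$. The main theorem of [S] (Theorem 5.7) states that, under a properness hypothesis,

$$\operatorname{tr}(\tau\times hf^p\mid H^*_\xi)=\sum_{\alpha(\gamma_0;\gamma,\delta)=1}c(\gamma_0;\gamma,\delta)\,O_\gamma(f^p)\,TO_{\delta\sigma}(\phi_{\tau,h})\operatorname{tr}\xi(\gamma_0).\tag{1}$$

The function $\phi_{\tau,h}$ on $G(\mathbb Q_{p^r})$ is defined by the cohomology of deformation spaces of $p$-divisible groups. To compare (1) with an automorphic trace formula one must know its transfers. Scholze and Shin conjectured what they are [SS, Conjectures 7.1, 7.2].

### Previous results

- Lan and Stroh [LS, §6.4] removed the properness hypothesis from (1), using compactly supported cohomology and $r$ sufficiently large.
- Scholze and Shin [SS] proved their conjecture in the EL cases, that is, for products of Weil restrictions of general linear groups. Chi and Haines [CH] treated inner forms of these groups. Bertoloni Meli and Youcis [BY] treated trivial endoscopy for unramified unitary groups. These proofs are global.
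- Haines and Richarz [HR] computed the analogous semisimple test functions of parahoric local models.
- The related averaging formula for Rapoport–Zink spaces was proved by Shin [Sh] in the unramified EL case. Bertoloni Meli [BM] treated PEL cases under automorphic hypotheses, and Hamann [Ha] treated sufficiently generic toral parameters.
- For general groups, Hansen, Kaletha and Weinstein [HKW] computed Hecke operators on characters, but only on elliptic elements and without the Weil group action.

I know of no earlier determination of the transfer of $\phi_{\tau,h}$ at arbitrary level for $\mathrm{GSp}_{2g}$ with $g\ge2$.

### New results

Let $\varphi_\pi$ be the Fargues–Scholze parameter of $\pi$. Let $z_\tau$ be the element of the Bernstein center of $G(\mathbb Q_p)$ acting on each irreducible $\pi$ by

$$z_\tau(\pi)=p^{rd/2}\operatorname{tr}\big(\varphi_\pi(\tau)\mid r_{-\mu}\big).$$

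**Theorem 1.** Let $p$ be odd. For all PEL data of [S, §5], proper or not, all $\tau,h$ as above, and all semisimple $\gamma\in G(\mathbb Q_p)$,

$$SO_\gamma(z_\tau*h)=\sum_{\delta:\ N\delta\sim\gamma}e(G_{\delta\sigma})\,TO_{\delta\sigma}(\phi_{\tau,h}).$$

The sum is over $\sigma$-conjugacy classes whose norm is stably conjugate to $\gamma$, and $e$ is the Kottwitz sign.

For $f\in C_c^\infty(\mathbf G(\mathbb A_f))$, define the elliptic stable trace

$$ST_\xi(f)=\operatorname{Tam}(\mathbf G)\sum_{\gamma_0}\frac{e(I_\infty)\operatorname{tr}\xi(\gamma_0)}{\operatorname{vol}(A_{\mathbf G}(\mathbb R)^\circ\backslash I_\infty(\mathbb R))}\,SO_{\gamma_0}(f).$$

Here $\operatorname{Tam}$ is the Tamagawa number and $\gamma_0$ runs over the $\mathbb R$-elliptic stable classes of $\mathbf G(\mathbb Q)$. The group $I_\infty$ is the real inner form of the centralizer $I_0$ of $\gamma_0$ that is compact modulo center. Call $f^p$ *stabilizing* if its $\kappa$-orbital integral at each such $\gamma_0$ vanishes for all $\kappa\ne1$ in $\mathfrak K(I_0/\mathbb Q)$.

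**Theorem 2.** Let $p$ be odd. The stable ($\kappa=1$) part of the right side of (1) is $ST_\xi((z_\tau*h)f^p)$. Hence, whenever (1) holds and $f^p$ is stabilizing,

$$\operatorname{tr}(\tau\times hf^p\mid H^*_\xi)=ST_\xi\big((z_\tau*h)f^p\big).$$

Section 8 gives examples, including Siegel modular varieties of every genus.

Both theorems rest on a local result. To a stable virtual character $\Theta$ we attach a virtual sheaf $\mathcal F_\Theta$ on $\mathrm{Bun}_G$. Its normalized stalks are the transfers of the Jacquet modules of $\Theta$. The notation is made precise in §2.

**Theorem 3.** Let $G$ be any quasi-split connected reductive group over a finite extension $F$ of $\mathbb Q_p$, with $p$ arbitrary. Let $E/F$ be finite, let $V$ be an algebraic representation of $\hat G\rtimes W_E$ with finite image on $W_E$, and let $\tau\in W_E$. For every stable virtual character $\Theta$ of $G(F)$,

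$$T_V[\tau]\,\mathcal F_\Theta=z_{V,\tau}\,\mathcal F_\Theta .$$

We do not compute the transfers of $\phi_{\tau,h}$ to proper endoscopic groups. We do not compare $\varphi_\pi$ with other constructions of parameters.

The use of Hecke operators on elliptic characters to study stability is due to Fu [Fu]; see also Kazhdan–Varshavsky [KV]. The new steps here are the treatment of the Weil action in §4 and the wall-crossing argument in §5, which reaches non-elliptic elements.

## 2. Preliminaries

In §§2–6, $G/F$ is as in Theorem 3. Levi subgroups contain a fixed maximally split maximal torus $T_0$. We write $A_M$ for the split center of $M$, and put $\mathfrak a_M=X_*(A_M)_{\mathbb Q}$ and $\mathfrak a_M^*=X^*(M)_F\otimes\mathbb Q$. Induction and the Jacquet functors $r_P$ are normalized.

### 2.1. Characters

For a reductive group $H/F$, let $R(H)$ be the $\Lambda$-span of its irreducible characters. Let $\bar R(H)$ be the quotient by the properly induced characters. An irreducible representation is *elliptic* if it is nonzero in $\bar R(H)$. We use the following facts.

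**(R1)** A class in $R(H)$ vanishes in $\bar R(H)$ exactly when it vanishes on the elliptic regular set [Ka]. There are countably many elliptic representations up to unramified twist. Some polynomial in the operators $\operatorname{Ind}_P r_P$, $P\ne H$, with constant term $1$, kills all properly induced characters [BDK]. By induction, a class is zero if it and all its Jacquet modules vanish in the spaces $\bar R$.

**(R2)** With the central character on $A_H$ fixed, the Euler–Poincaré pairing is the elliptic inner product of characters [SSt].

**(R3)** Let $P=MU$. If $m\in M(F)$ is regular and all its eigenvalues on $\operatorname{Lie}U$ have absolute value $<1$, then $\Theta(m)=\delta_P^{1/2}(m)\,(r_P\Theta)(m)$ [Ca].

**(R4)** Let $H$ be quasi-split. A stable virtual character of $H$, transported to an inner form along stable conjugacy without signs, is a virtual character. A test function killed by all stable virtual characters has vanishing regular stable orbital integrals. See [Ar], [MW, XI].

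By (R3), Jacquet functors preserve stability and commute with this transfer. Together with (R1), this reduces (R4) to the tempered case treated in [Ar].

### 2.2. Sheaves

We use $D(\mathrm{Bun}_G,\Lambda)$ from [FS], with the six functors as in [HHS], which rest on [S2].

For $b\in B(G)$, let $i_b$ be the inclusion of the stratum and put $d_b=\langle2\rho,\nu_b\rangle$. Let $P_b=M_bU_b$ be the Harder–Narasimhan parabolic, so that $\operatorname{Lie}U_b$ gives a bundle of positive slopes. The group $G_b$ is an inner form of $M_b$. Let $\delta_b$ be the character of $G_b(F)$ corresponding to $\delta_{P_b}$.

Call a sheaf $A$ *locally finite* if each $i_b^*A$ has total cohomology of finite length. Its class in $\mathcal R(G):=\prod_bR(G_b)$ has components

$$A_b=(-1)^{\langle2\rho,\kappa(b)\rangle}\,\delta_b^{-1/2}\,[i_b^*A].\tag{2}$$

For a stable $\Theta$, let $(\mathcal F_\Theta)_b$ be the transfer of $r_{P_b}\Theta$ to $G_b$.

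We normalize Hecke operators so that, for $V$ of extreme weight $\nu$, the stalk of $T_VA$ at $1$ depends on $A$ on $B(G,\nu)$. For tori this corresponds to class field theory sending geometric Frobenius elements to uniformizers. We need the following results.

**(S1)** [FS, IX.2] The functor $T_V$ preserves compact objects and ULA objects. It carries a $W_E$-action and has $T_{V^\vee}$ as a two-sided adjoint.

**(S2)** [FS, X.1] Let $X=\hat G\tau\subset{}^LG$. Through the spectral action and evaluation at $\tau$, every $\hat G$-equivariant regular map $f:X\to\operatorname{Hom}(V,W)$ gives a transformation $T_V\to T_W$. This respects sums, composition and tensor products. The map $x\mapsto x|_V$ gives the action of $\tau$. Invariant functions on $X$ give excursion operators.

**(S3)** [FS, IX.5–IX.7] Parameters are compatible with twists, contragredients and parabolic induction. Excursion operators commute with Hecke operators. They act on the constituents of $\delta_b^{-1/2}i_b^*A$ and $\delta_b^{-1/2}i_b^!A$ through their parameters, composed with ${}^LG_b\to{}^LG$.

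**(S4)** [HHS, §§1.2, 1.3, 2.1] Consider $\mathrm{Bun}_M\xleftarrow{\mathfrak q}\mathrm{Bun}_P\xrightarrow{\mathfrak p}\mathrm{Bun}_G$. Put

$$\mathcal I=\delta_P^{1/2}[\dim\mathrm{Bun}_P],\qquad CT_P=\mathcal I\otimes\mathfrak q_!\mathfrak p^*.$$

The map $\mathfrak q$ is smooth, and $\mathfrak q^*\mathcal I^{2}$ is the dualizing complex of both $\mathfrak q$ and $\mathrm{Bun}_P$. One has

$$CT_{\bar P}\cong\mathcal I^{-1}\otimes\mathfrak q_*\mathfrak p^!,\qquad \mathbb D\,CT_P\cong CT_{\bar P}\,\mathbb D.$$

The functors $CT_P$ and $i_b^!$ preserve ULA objects, and they preserve compactness on each component. The left adjoint of $CT_P$ preserves compact objects.

Each stalk of $T_VA$, $CT_PA$ or $\mathbb DA$ depends only on $A$ on a quasi-compact open set. So these functors preserve local finiteness and induce linear maps on the spaces $\mathcal R$. Linear identities between these maps can be checked on classes of finite support. Constant terms are transitive, by base change.

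For $f:X\to\operatorname{End}V$ as in (S2), define $T_V[f]$ on $\mathcal R(G)$ by weighting each generalized eigenspace of $f$ on the stalks of $T_VA$ by its eigenvalue. In particular

$$T_V[\tau]=\sum_\alpha\alpha\,T_V^\alpha ,$$

where $T_V^\alpha$ takes the generalized $\alpha$-eigenspace of $\tau$. By Cayley–Hamilton, on classes with parameter $\varphi$ only eigenvalues $\alpha$ of $\varphi(\tau)|_V$ occur.

The operator $z_{V,\tau}$ multiplies each constituent with parameter $\varphi$ by $\operatorname{tr}(\varphi(\tau)\mid V)$.

### 2.3. Constant terms

Let $\beta\in B(M)$ be basic, with image $b\in B(G)$. Call $\beta$ *$P$-positive* if $\operatorname{Lie}U$ gives a bundle of slopes $\ge0$. Then $P$ defines a parabolic $P_\beta\subset G_b$ with Levi $M_\beta$. Since $G$ is quasi-split, every parabolic of every $G_b$ arises in this way.

**Lemma 2.1.**

(a) If $\beta$ is $P$-positive, then $(CT_PA)_\beta=r_{P_\beta}(A_b)$.

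(b) If $P$ is maximal and $\beta$ is not $P$-positive, then $(CT_PA)_\beta$ is given by (2) with $i_b^!$ in place of $i_b^*$.

*Proof.* In (a), the preimage of the stratum $\beta$ in $\mathrm{Bun}_P$ classifies torsors under $P_\beta(F)\ltimes\operatorname{Aut}(\mathcal E_b)^\circ$. This is because bundles of slopes $\ge0$ have locally vanishing $H^1$. On this preimage, $\mathfrak q_!(-\otimes\mathfrak q^*\mathcal I^2)$ is left adjoint to $\mathfrak q^*$, so it is the unnormalized Jacquet functor. Now use $\delta_P=\delta_{P_\beta}\delta_b$ and $\langle2\rho_U,\kappa_M(\beta)\rangle=-d_b$.

In (b), $\beta$ is strictly $\bar P$-positive. The open preimage of $\beta$ in $\mathrm{Bun}_{\bar P}$ then maps isomorphically to the stratum $b$. Apply the $\mathfrak q_*\mathfrak p^!$ description in (S4). ∎

The next compatibility is announced in [HHS]; see [Ha] for Borel subgroups. We prove the form we need.

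**Lemma 2.2.** On $\mathcal R(G)$ we have $CT_P\circ T_V^\alpha=T^\alpha_{V|\hat M}\circ CT_P$.

*Proof.* Work over $\mathrm{Div}^1_E$, and write $T_V=h_{2!}(h_1^*(-)\otimes\mathcal S_V)$. Decompose $\mathrm{Gr}_P$, the fiber of $h_1$ on the Hecke stack of $P$, by the degree $n=\langle2\rho_U,\cdot\rangle$. This gives $\mathrm{Hck}_P=\bigsqcup\mathrm{Hck}_P^n$ and a matching decomposition $V|_{\hat M}=\bigoplus V_n$.

The $\mathrm{Hck}_P^n$ stratify $\mathrm{Hck}_G\times_{h_2}\mathrm{Bun}_P$, and finitely many of them meet the support of $\mathcal S_V$ [FS, VI.3]. So $\mathfrak q_!\mathfrak p^*T_VA$ has a finite $W_E$-equivariant filtration by pushforwards from these strata.

Compute each pushforward through the map

$$\mathrm{Hck}_P^n\to\mathrm{Bun}_P\times_{\mathrm{Bun}_M,h_1}\mathrm{Hck}_M^n .$$

This map is a base change of $L^+P\backslash\mathrm{Gr}_P^n\to L^+P\backslash\mathrm{Gr}_M^n$. By the compatibility of geometric Satake with constant terms [FS, VI.7, IX.7.1], it sends $\mathcal S_V$ to $\mathcal S_{V_n}[-n](-n/2)$. The graded pieces are therefore

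$$T_{V_n}(\mathfrak q_!\mathfrak p^*A)[-n](-n/2).$$

It remains to show that $h_2^*\mathcal I\cong h_1^*\mathcal I[n](n/2)$ on $\mathrm{Hck}_M^n$. The sheaf $\mathcal I$ is pulled back from $\mathrm{Bun}_{\mathbb G_m}$ along $2\rho_U$. So class field theory gives this isomorphism up to the signs of the shift and the twist, and those signs do not depend on $n$.

To fix the signs, take the $L^+P$-orbit of a strictly $P$-dominant $\eta\in X_*(A_M)$. The corresponding substack of $\mathrm{Hck}_P^n$ is an iterated affine bundle of dimension $n$ under $h_1$, and it maps isomorphically under $h_2$. Comparing dualizing complexes gives $h_2^*\mathcal I^2\cong h_1^*\mathcal I^2[2n](n)$, as required. ∎

## 3. Elliptic parts and unramified families

Put $\mathcal E(G)=\prod_{b\text{ basic}}\bar R(G_b)$. Let $\mathrm{el}:\mathcal R(G)\to\mathcal E(G)$ be the projection, and set

$$c_P=\mathrm{el}\circ CT_P:\mathcal R(G)\to\mathcal E(M).$$

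By (R1) and Lemma 2.1(a),

$$A=0\iff c_P(A)_\beta=0\ \text{ for all }P\text{ and all }P\text{-positive }\beta.\tag{3}$$

Let $L$ be a Levi subgroup, let $\beta\in B(L)$ be basic with image $b$, and let $\rho$ be an elliptic representation of $L_\beta(F)$. Write $I(L,\beta,\rho)\in\mathcal R(G)$ for the class supported at $b$ with component $\operatorname{Ind}\rho$. These classes span the classes of finite support. Those with $L\ne G$ span the ones killed by $\mathrm{el}$.

**Exponents.** Fix $\tau_0\in W_F$ of positive degree that acts trivially on $\hat G$. For all $(L,\beta)$, choose representatives $\rho_0$ of the elliptic representations modulo unramified twist. Conjugate the semisimple part of each $\varphi_{\rho_0}(\tau_0)$ into $\hat T_0$. The coordinates of all these elements generate a countable subgroup $C\subset\Lambda^\times$.

Let $v:\Lambda^\times/C\to\mathbb Q$ be a homomorphism. Applying $v$ to the semisimple part of $\varphi(\tau_0)$ gives a Weyl orbit in $X^*(T_0)_{\mathbb Q}$, which we call the *exponent* of $\varphi$. By construction and (S3),

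$$\text{an elliptic representation of }L_\beta(F)\text{ has exponent in }\mathfrak a_L^*.\tag{4}$$

Call $\rho_0\otimes\chi$ *very general* if the coordinates of $\chi\in X^*(L)_F\otimes\Lambda^\times$ are linearly independent in $(\Lambda^\times/C)\otimes\mathbb Q$. Such $\chi$ are Zariski dense, since $\Lambda$ is uncountable.

For a very general $\rho$ we can choose $v$ so that the exponent is orthogonal only to the coroots of $L$, and we always do so. We also use that Galois-invariant exponents conjugate under the absolute Weyl group are conjugate under the relative Weyl group.

**Lemma 3.1.** Let $\Psi$ be $\mathrm{el}\circ T_V[f]$, $c_P$, or $c_P-c_{\bar P}$. If $\Psi$ kills $I(L,\beta,\rho_0\otimes\chi)$ for all very general twists, then it does so for all $\chi$.

*Proof.* Let $A_\chi$ be the corresponding algebraic family of sheaves. For compact $B$, the complexes $R\operatorname{Hom}(B,A_\chi)$ are the fibers of a perfect complex on the torus of characters $\chi$. Indeed, this is clear for the compact generators that corepresent pro-$p$ invariants of stalks.

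By (S1) and (S4), pro-$p$ invariants of stalks of $T_V(-)$ and $CT_P(-)$ are corepresented by compact objects. So the value of $\Psi(A_\chi)$ on a test function with elliptic regular support is a regular function of $\chi$. It vanishes on a dense set, hence everywhere. ∎

**Lemma 3.2.**

(a) The operators $T_V[f]$ and $T_V^\alpha$ descend to $\mathcal E(G)$.

(b) If $P$ is maximal and $L$ has corank at least $2$, then $c_PI(L,\beta,\rho)=0$.

*Proof.* Let $L\ne G$. By Lemma 3.1 we may take $\rho$ very general.

By (S3), all constituents of stalks of $T_VI(L,\beta,\rho)$ have noncentral exponent. By (4), those at basic points are not elliptic. So $T_V[f]$ descends. On a class of finite support, $T_V^\alpha$ equals $T_V[f]$ for a polynomial $f$ in $x|_V$, so it descends too.

For (b), Lemma 2.1 and (S3) show that the constituents of $CT_PI(L,\beta,\rho)$ at basic points have exponent conjugate to that of $\rho$. Such an exponent cannot lie in $\mathfrak a_M^*$, since $M$ is contained in no conjugate of $L$. ∎

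Let $T\subset G$ be an elliptic maximal torus, $\gamma\in T(F)$ strongly regular, and $\lambda\in B(T)=X_*(T)_\Gamma$. For $u\in\mathcal E(G)$, let $u(\gamma,\lambda)$ be the value of $u_\lambda$ at $\gamma\in T(F)\subset G_\lambda(F)$. These values determine $u$.

In this notation the character formula [HKW, Theorem 6.5.2], applied to the inner forms $G_b$, reads

$$(T_Vu)(\gamma,\lambda)=\sum_{\nu\in X_*(T)}\dim V[\nu]\;u(\gamma,\lambda+\nu).\tag{5}$$

The sign in [HKW] is absorbed by (2). By Lemma 3.2(a), it does not matter how sheaves are extended from the basic strata.

Call $u$ *stable* if $u(\gamma,\lambda)$ is independent of $\lambda$. In that case $T_Vu=(\dim V)u$ for all $V$.

## 4. The Weil action on stable elliptic classes

**Proposition 4.1.** If $u\in\mathcal E(G)$ is stable, then $T_V[\tau]u=z_{V,\tau}u$.

*Proof.* Put $N=T_V[\tau]-z_{V,\tau}$. We show that a power of $N$ kills $u$, and then that $N$ is a normal operator.

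*Step 1: nilpotence.* By Peter–Weyl,

$$\mathcal A:=\mathcal O(\hat G\times X)^{\hat G}=\bigoplus_{W\text{ irreducible}}(\operatorname{End}W\otimes\mathcal O(X))^{\hat G},$$

where $f$ corresponds to the function $\operatorname{tr}(sf(x)\mid W)$.

The operators $T_W[f]$ are linear in $f$ and multiplicative under tensor products. They satisfy $T_W[gf]=T_{W'}[fg]$, because characters are traces. Hence $\operatorname{tr}(sf(x)\mid W)\mapsto T_W[f]$, for arbitrary $W$, defines an action of the commutative ring $\mathcal A$ on $\mathcal E(G)$.

Let $\mathfrak i\subset\mathcal O(\hat G\times X)$ be the ideal of the equation $sxs^{-1}=x$. We claim that $\mathfrak i^{\hat G}$ acts by zero.

Choose an equivariant closed embedding $a:X\to W_0$ into a representation. By complete reducibility and Peter–Weyl, $\mathfrak i^{\hat G}$ is spanned by the functions

$$\operatorname{tr}\Big(w\mapsto g(x)\big(sw\otimes(s\,a(x)-a(x))\big)\Big),$$

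with $g:X\to\operatorname{Hom}(W\otimes W_0,W)$ equivariant. Put $f(x)w=w\otimes a(x)$. The displayed function equals

$$\operatorname{tr}(sfg\mid W\otimes W_0)-\operatorname{tr}(sgf\mid W),$$

so it acts by zero. This proves the claim.

The operator $N$ comes from the function $\operatorname{tr}((s-1)x\mid V)$. This function vanishes when $s$ is unipotent and commutes with $x$. By the Nullstellensatz and the Reynolds operator, a power of it lies in

$$\mathfrak i^{\hat G}+\sum_W\mathcal A\cdot\big(\operatorname{tr}(s\mid W)-\dim W\big).$$

This ideal kills $u$. Thus $N^ku=0$ for some $k$.

*Step 2: an inner product.* Let $Y=\operatorname{Hom}(X^*(G)_F,\mathbb Z)$. Let $\mathcal L$ be the rank one $\Lambda[Y]$-local system on $\mathrm{Bun}_G$ given by the universal unramified character.

For $b$ basic and $\pi,\pi'$ of finite length, the space $\operatorname{Ext}^*_{G_b(F)}(\pi\otimes\Lambda[Y],\pi')$ is finite-dimensional. Let $\langle\pi,\pi'\rangle$ be the Euler characteristic of its $Y$-unipotent part.

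By Shapiro's lemma, this part is also the unipotent part of $\operatorname{Ext}^*$ over the kernel of $G_b(F)\to Y$. For irreducible $\pi,\pi'$ it vanishes unless their central characters agree on $A_G$. When they agree, it is $\operatorname{Ext}^*$ with that central character fixed. By (R1) and (R2), the pairing extends to a positive definite Hermitian form on $\bar R(G_b)$. Classes with distinct parameters are orthogonal.

We claim that $T_V^\alpha$ is adjoint to $T_{V^\vee}^{1/\alpha}$. We may assume that $Z(\hat G)^{\Gamma,\circ}$ acts on $V$ by a character. Then

$$T_V(A\otimes\mathcal L)\cong T_V(A)\otimes\mathcal L,$$

with $\tau$ acting as $\tau\otimes y$ for some $y\in Y$, by the projection formula and class field theory. For basic $b,b'$, adjunction gives

$$R\operatorname{Hom}\big(T_V(i_{b!}\pi\otimes\mathcal L),\,i_{b'*}\pi'\big)=R\operatorname{Hom}\big(i_{b!}\pi\otimes\mathcal L,\,T_{V^\vee}i_{b'*}\pi'\big).$$

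Here $\tau$ on $T_V$ corresponds to $\tau^{-1}$ on $T_{V^\vee}$. On the $Y$-unipotent part, the factor $y$ does not change generalized eigenvalues. Taking Euler characteristics of the generalized eigenspaces, and using Lemma 3.2(a), proves the claim.

*Step 3: conclusion.* Let $\mathcal E^{\rm per}\subset\mathcal E(G)$ consist of the classes invariant under translation by $X_*(A_G)$. It contains $u$. It is preserved by all our operators, since the translations are Hecke operators.

Summing the forms of Step 2 over the finite set $B(G)_{\rm basic}/X_*(A_G)$ gives an inner product on $\mathcal E^{\rm per}$. The adjoint of $N$ is

$$N^*=\sum_\alpha\bar\alpha\,T_{V^\vee}^{1/\alpha}-\overline{z_{V,\tau}}.$$

The operators $T_W^\alpha$ commute with one another and preserve parameters. So $N^*$ commutes with $N$. For a normal operator, $N^ku=0$ implies $Nu=0$. ∎

## 5. Wall-crossing

Let $P=MU$ be a maximal proper parabolic, and put $\Delta=c_P-c_{\bar P}$. For basic $\beta\in B(M)$ with image $b$, put $m(\beta)=\langle2\rho_U,\nu_\beta\rangle\in\mathbb Z$. Then $|m(\beta)|=d_b$.

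**Lemma 5.1.** If $\mathrm{el}(A)=0$, then $\Delta A=0$.

*Proof.* By Lemma 3.1 it suffices to treat $A=I(L,\beta,\rho)$ with $L\ne G$ and $\rho$ very general. Then only noncentral exponents occur in $\Delta A$.

So fix $v$ and $\zeta\in\mathfrak a_M^*\smallsetminus\mathfrak a_G^*$, and let a superscript $\zeta$ denote the part of exponent $\zeta$. We show that $\Delta^\zeta=0$ on all of $\mathcal R(G)$.

*Step 1: translations.* Let $\eta\in X_*(A_M)$, and let $V$ be the irreducible representation of $\hat G$ of extreme weight $\eta$. The element $\zeta$ has the same strict sign on all coroots of $U$. Also $\eta$ is a character of $\hat M$. Hence $\eta$ is the only weight $\nu$ of $V$ with $\langle\zeta,\nu\rangle=\langle\zeta,\eta\rangle$.

Using the eigenvalues of $\tau_0$, put

$$S_\eta=\sum_{v(\alpha)=\langle\zeta,\eta\rangle}T_V^\alpha .$$

By Lemma 2.2, the Cayley–Hamilton constraint on eigenvalues, and (5),

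$$c_Q^\zeta(S_\eta A)_\beta=c_Q^\zeta(A)_{\beta+\eta}\qquad(Q=P,\bar P).\tag{6}$$

Here $M_{\beta+\eta}=M_\beta$.

*Step 2: triangularity.* For each $\beta$ choose $Q\in\{P,\bar P\}$ for which $\beta$ is positive, and put $s(A)_\beta=c_Q^\zeta(A)_\beta$.

Suppose a class $I(L,\beta',\rho)$ is not killed by both $c_P^\zeta$ and $c_{\bar P}^\zeta$. After conjugation, $\rho$ has exponent $\zeta$, so $L\subset M$ by (4). Lemma 3.2(b) then gives $L=M$.

For $A=I(M,\beta',\rho)$ with $\rho$ of exponent $\zeta$, we claim:

1. $s(A)_\beta$ equals $\rho$ if $\beta=\beta'$, and is zero otherwise.
2. $\Delta^\zeta(A)_\beta=0$ unless $|m(\beta')|<|m(\beta)|$.

For the first claim, Lemma 2.1(a) lets us assume that $\beta$ and $\beta'$ have the same image in $B(G)$. The kernel of $\pi_1(M)_\Gamma\to\pi_1(G)_\Gamma$ is torsion-free, so $\beta$ is determined by this image and $\nu_\beta$.

If $m(\beta)\ne0$, it follows that either $\beta=\beta'$, or $\beta=w\beta'$ for a nontrivial $w\in N_G(M)(F)/M(F)$. In the second case the stalk is $w\rho$, whose exponent is $w\zeta\ne\zeta$.

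If $m(\beta)=0$, then $\beta=\beta'$. By the geometric lemma, both Jacquet modules of $\operatorname{Ind}\rho$ equal $\sum_ww\rho$ in $\bar R(M_\beta)$. The part of exponent $\zeta$ is $\rho$.

This proves the first claim, and also the second when $m(\beta)=0$. When $m(\beta)\ne0$, Lemma 2.1 shows that $\Delta(A)_\beta$ is, up to sign, the difference of the stalk and the costalk at $b$. It vanishes unless $A$ is supported at a strict generalization $b'$ of $b$. In that case $d_{b'}<d_b$, which proves the second claim.

Consequently there are linear maps $k_{\beta,\beta'}$ such that, for all $A$,

$$\Delta^\zeta(A)_\beta=\sum_{\beta'}k_{\beta,\beta'}\,s(A)_{\beta'},\qquad k_{\beta,\beta'}=0\ \text{ unless }\ |m(\beta')|<|m(\beta)|.\tag{7}$$

The sum is finite, and the first claim shows that the $k_{\beta,\beta'}$ are unique.

*Step 3: induction on $|m(\beta)|$.* Assume that $\Delta^\zeta(-)_{\beta'}=0$ whenever $|m(\beta')|<|m(\beta)|$. For these $\beta'$, formula (6) gives $s(S_\eta A)_{\beta'}=s(A)_{\beta'+\eta}$. Applying (7) to $S_\eta A$ yields

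$$k_{\beta+\eta,\beta'+\eta}=k_{\beta,\beta'}.$$

If $k_{\beta,\beta'}\ne0$, then (7) forces

$$|m(\beta')+m(\eta)|<|m(\beta)+m(\eta)|\quad\text{for all }\eta.$$

Letting $m(\eta)\to+\infty$ gives $m(\beta')<m(\beta)$. Letting $m(\eta)\to-\infty$ gives the opposite inequality. So all $k_{\beta,\beta'}$ vanish. ∎

**Proposition 5.2.** If $\mathrm{el}(A)$ is stable, then $\Delta A\in\mathcal E(M)$ is stable.

*Proof.* Put $u=\Delta A$. Fix a strongly regular $\gamma$ in an elliptic maximal torus $T$ of $M$.

For every representation $V$ of $\hat G$ we have $\mathrm{el}(T_VA-(\dim V)A)=0$. Lemmas 5.1 and 2.2, with (5) for $M$, give

$$\sum_\nu\dim V[\nu]\,\big(u(\gamma,\lambda+\nu)-u(\gamma,\lambda)\big)=0.\tag{8}$$

In $\Lambda[B(T)]=\mathcal O(\hat T^\Gamma)$, the functions $\operatorname{tr}_V-\dim V$ have the identity as their only common zero. So a power of the augmentation ideal kills $u(\gamma,-)$. This function is therefore a polynomial on $B(T)\otimes\mathbb Q=\mathfrak a_M$.

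Taking $V$ one-dimensional in (8) shows that it is invariant under $\mathfrak a_G$. So it is a polynomial in $m(\lambda)$.

Now take $V=\hat{\mathfrak g}$. Suppose the polynomial has degree $k\ge2$ and leading coefficient $a$. Then the left side of (8) has coefficient $a\binom k2\sum_{\alpha^\vee}m(\alpha^\vee)^2\ne0$ in degree $k-2$, which is impossible. Hence

$$u(\gamma,\lambda)=a_0(\gamma)+a_1(\gamma)\,m(\lambda).$$

To see that $a_1=0$, let $\theta$ be an $F$-automorphism of $G$ acting on $T_0$ by inversion. It exists because $G$ is quasi-split. It preserves $M$, exchanges $P$ and $\bar P$, and acts by $-1$ on $\mathfrak a_M$. Moreover $\theta(\gamma)^{-1}$ is stably conjugate to $\gamma$, both for $G$ and for $M$.

Put $A'=\theta^*\mathbb DA$. Stability gives $\mathrm{el}(A')=\mathrm{el}(A)$, so $\Delta A'=u$ by Lemma 5.1. On the other hand, $\theta$ and $\mathbb D$ each exchange $P$ and $\bar P$. Therefore

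$$(\Delta A')(\gamma,\lambda)=u(\theta(\gamma)^{-1},\theta\lambda)=a_0(\gamma)-a_1(\gamma)\,m(\lambda).$$

Thus $a_1=0$. ∎

## 6. Proof of Theorem 3

We first show that, for all $P=MU$ and all $\lambda$,

$$c_P(\mathcal F_\Theta)(\gamma,\lambda)=(r_P\Theta)(\gamma).\tag{9}$$

For $P$-positive $\lambda$ this follows from Lemma 2.1(a) and the compatibility of transfer with Jacquet functors. In particular (9) holds for $M=G$, and it always holds at $\lambda=0$.

We argue by induction on the corank of $M$. Let $P,P'$ be adjacent parabolics with Levi $M$. They lie in a parabolic $Q$ whose Levi $L$ contains $P\cap L$ and $P'\cap L$ as opposite maximal parabolics.

By induction, $\mathrm{el}(CT_Q\mathcal F_\Theta)$ is stable. Proposition 5.2 for $L$ then shows that $(c_P-c_{P'})(\mathcal F_\Theta)$ is independent of $\lambda$. Evaluating at $\lambda=0$ shows that it equals $r_P\Theta-r_{P'}\Theta$.

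So the difference of the two sides of (9) does not depend on the parabolic $P$ with Levi $M$. Choosing $P$ for which $\lambda$ is positive proves (9).

Thus every $c_P(\mathcal F_\Theta)$ is stable. By Lemma 2.2 and Proposition 4.1 for $M$,

$$c_P(T_V[\tau]\mathcal F_\Theta)=T_{V|\hat M}[\tau]\,c_P(\mathcal F_\Theta)=z_{V|\hat M,\tau}\,c_P(\mathcal F_\Theta).$$

At $P$-positive points the last class equals $c_P(z_{V,\tau}\mathcal F_\Theta)$, by Lemma 2.1(a) and (S3). Now apply (3). ∎

## 7. Proof of Theorem 1

Return to the setting of §1, with $p$ odd. Choose a normal pro-$p$ open subgroup $K\subset\mathbf G(\mathbb Z_p)$ under which $h$ is bi-invariant. Put $h^\vee(g)=h(g^{-1})$.

### 7.1. Rapoport–Zink spaces

If $\phi_{\tau,h}(\delta)\ne0$, the associated $p$-divisible group lifts to characteristic zero. So the class of $\delta$ lies in $B(G,-\mu)$.

Fix a decent representative $b$ of such a class, and put $J=G_b(\mathbb Q_p)$ and $\Phi=b\sigma$. Let $\mathfrak M$ be the Rapoport–Zink space whose framing object has covariant Frobenius $p\Phi$. Write $\overline{\mathfrak M}$ for its reduced scheme and $\mathcal M_{b,K}$ for its geometric generic fiber of level $K$. We use three standard facts.

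**(a)** The irreducible components of $\overline{\mathfrak M}$ are projective and form a locally finite family. They have compact open stabilizers in $J$ and fall into finitely many $J$-orbits [RZ, Chapters 2–3], [RZ2].

**(b)** Since $G$ is quasi-split, $b$ occurs in the Shimura variety [KMS, Theorem 1]. So $\mathfrak M$ uniformizes an isogeny class [RZ, Theorem 6.23]. In particular all its points have controlled cohomology [S, Proposition 5.4].

The level $K$ nearby cycles form an equivariant constructible complex $\Psi$ on $\overline{\mathfrak M}$. For a projective subscheme $Z$ with tube $]Z[_K$, we have $H^*(Z,\Psi)=H^*(]Z[_K)$. This space is dual to $H_c^{2d-*}(]Z[_K)(d)$, and the stabilizer of $Z$ in $J$ acts smoothly on it [Be], [Fa].

**(c)** By [S, Lemma 3.1], Dieudonné theory embeds the points of $\overline{\mathfrak M}$ in $G(\breve{\mathbb Q}_p)/\mathbf G(\breve{\mathbb Z}_p)$. The group $J$ acts by left translation. Through the Weil descent datum, $\tau$ acts by $\Phi^{-r}$.

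If $\delta=g^{-1}b\sigma(g)$ lies in $G(\mathbb Q_{p^r})$, put $j_\delta=g\,N\delta\,g^{-1}\in J$. Then

$$g^{-1}(j_\delta^{-1}\Phi^r)g=\sigma^r .$$

Conversely, if $g^{-1}(j^{-1}\Phi^r)g=\sigma^r$, then $\sigma^r$ fixes $g^{-1}b\sigma(g)$.

So $\delta\mapsto j_\delta$ is a bijection from the $\sigma$-conjugacy classes of $G(\mathbb Q_{p^r})$ lying in $b$ onto the conjugacy classes of those $j\in J$ for which $j^{-1}\Phi^r$ is conjugate to $\sigma^r$. It identifies twisted centralizers with centralizers.

**Lemma 7.1.** There is $f_b\in C_c^\infty(J)$ with the following properties.

(i) For every $\rho$ of finite length,

$$\operatorname{tr}\big(\tau^{-1}\times h^\vee\mid R\Gamma_c(\mathcal M_{b,K})\otimes^L_J\rho\big)=p^{-rd}\int_Jf_b(j)\,\Theta_\rho(j^{-1})\,dj .$$

(ii) For strongly $G$-regular $j$, the orbital integral $O_j(f_b)$ equals $TO_{\delta\sigma}(\phi_{\tau,h})$ if $j$ is conjugate to $j_\delta$. It is zero if there is no such $\delta$.

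*Proof.* We use the covering by tubes, as in [Fa]. Let $S$ run over the nonempty finite sets of components with nonempty intersection $Z_S$, and let $J_S$ be the stabilizer of $S$. If $j\tau S=S$, put

$$t_S(j)=(-1)^{|S|-1}\operatorname{sgn}(j\tau|_S)\operatorname{tr}\big(j\tau\times h\mid H^*(Z_S,\Psi)\big).$$

Otherwise put $t_S(j)=0$. Define

$$f_b=\sum_{S\bmod J}\operatorname{vol}(J_S)^{-1}t_S .$$

By (a) and (b), $f_b\in C_c^\infty(J)$.

The Čech spectral sequence for $H_c^*(\mathcal M_{b,K})$ is equivariant. Its initial terms are finite sums of the projective $J$-modules

$$\operatorname{c-Ind}_{J_S}^J\big(H_c^i(]Z_S[_K)\otimes\operatorname{sgn}\big).$$

Tensor with $\rho$ and take coinvariants. The trace on the summand indexed by $S$ is an average over the coset $\{j:j\tau S=S\}$. Poincaré duality converts it to the corresponding term of (i), and supplies the factor $p^{-rd}$.

For (ii), suppose $j\tau S=S$. By decency, a power of $j\tau$ differs from the Frobenius of a finite field model of $Z_S$ by a commuting element of $J_S$. That element has finite order on $Z_S$. So $j\tau$ is the geometric Frobenius of an $\mathbb F_{p^r}$-structure on the projective scheme $Z_S$. The Grothendieck–Lefschetz formula for Weil sheaves gives

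$$\operatorname{tr}\big(j\tau\times h\mid H^*(Z_S,\Psi)\big)=\sum_{x\in Z_S,\ j\tau x=x}\operatorname{tr}(j\tau\times h\mid\Psi_x).$$

Let $T$ be the centralizer of $j$ in $J$. Unfolding the orbital integral gives

$$O_j(f_b)=\sum_{S\bmod T}\operatorname{vol}(T_S)^{-1}t_S(j).$$

Insert the Lefschetz formula and group the terms by $x$. The sets $S$ with $x\in Z_S$ are the faces of a simplex. The sum of $(-1)^{|S|-1}\operatorname{sgn}(j\tau|_S)$ over the stable faces is the Lefschetz number of an automorphism of that simplex, which is $1$. Therefore

$$O_j(f_b)=\sum_{x\in T\backslash\operatorname{Fix}(j\tau)}\operatorname{vol}(T_x)^{-1}\operatorname{tr}(j\tau\times h\mid\Psi_x).\tag{10}$$

The group scheme $\mathbf G_{\mathbb Z_p}$ is smooth with connected fibers. If a fixed point exists, Lang's theorem and (c) show that $j=j_\delta$ for some $\delta=g^{-1}b\sigma(g)$.

In that case the fixed cosets are the $gw$ with $w\in G(\mathbb Q_{p^r})/\mathbf G(\mathbb Z_{p^r})$. Suppose $gw$ is a point $x$ of $\overline{\mathfrak M}$. Then $j\tau$ descends its $p$-divisible group to the one attached to $w^{-1}\delta\sigma(w)$, and the tube of $x$ is the deformation space of that group. By [S, Definition 4.1, Proposition 5.4], the local term at $x$ is $\phi_{\tau,h}(w^{-1}\delta\sigma(w))$.

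If $gw$ is not a point of $\overline{\mathfrak M}$, this value of $\phi_{\tau,h}$ is zero. So (10) equals $TO_{\delta\sigma}(\phi_{\tau,h})$. ∎

### 7.2. Comparison with Theorem 3

Let $V=r_{-\mu}$. The tower $\mathcal M_{b,K}$ is the local Shimura variety [SW, Corollary 24.3.5]. The Weil descent data agree, since both come from the Frobenius of the universal cover of the framing object.

At infinite level this tower is an $\operatorname{Aut}(\mathcal E_b)$-torsor over the $b$-stratum of the flag variety. The connected part of $\operatorname{Aut}(\mathcal E_b)$ has compactly supported cohomology $\delta_b[-2d_b]$, by (S4). This gives the standard formula

$$(i_1^*T_Vi_{b!}\rho)^K\cong R\Gamma_c(\mathcal M_{b,K})\otimes_J^L(\rho\otimes\delta_b^{-1})\,[d+2d_b](d/2).\tag{11}$$

Let $\Theta=\sum m_\pi\Theta_\pi$ be stable, and put $\Theta_b=(\mathcal F_\Theta)_b$. The sign in (2) is $(-1)^d$ on $B(G,-\mu)$, and it cancels the shift in (11).

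Take the component at $1$ of Theorem 3 for $\tau^{-1}$, and evaluate it on $h^\vee$. By (11) and Lemma 7.1(i),

$$p^{-rd/2}\sum_b\int f_b(j)\,(\delta_b^{-1/2}\Theta_b)(j^{-1})\,dj=\sum_\pi m_\pi\operatorname{tr}\big(\varphi_\pi(\tau^{-1})\mid V\big)\,\Theta_\pi(h^\vee).\tag{12}$$

By compatibility with contragredients, the right side is $p^{-rd/2}\,\Theta^\vee(z_\tau*h)$, where $\Theta^\vee(g)=\Theta(g^{-1})$.

By Lemma 7.1(ii), only the classes $j=j_\delta$ contribute on the left. On the part of isocrystal slope $s$, such a $j$ has eigenvalues of valuation $rs$. The isocrystal slopes of $\operatorname{Lie}U_b$ are negative, so $j^{-1}$ contracts $U_b$.

Let $\gamma\in G(\mathbb Q_p)$ be stably conjugate to $N\delta$, and let $D$ denote the Weyl discriminant. By (R3) and this contraction,

$$(\delta_b^{-1/2}\Theta_b)(j^{-1})=\delta_b(j)\,\Theta^\vee(\gamma),\qquad |D_G(\gamma)|=\delta_b(j)\,|D_{G_b}(j)| .$$

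The Weyl integration formula and Lemma 7.1(ii) now turn (12) into

$$\int|D_G(\gamma)|\,\Theta^\vee(\gamma)\sum_{N\delta\sim\gamma}TO_{\delta\sigma}(\phi_{\tau,h})\,d\gamma=\Theta^\vee(z_\tau*h).\tag{13}$$

The integral is over strongly regular stable classes.

By the existence of base change transfer [SS, §3.2], some $f\in C_c^\infty(G(\mathbb Q_p))$ satisfies the identities of Theorem 1 in place of $z_\tau*h$. The left side of (13) is then $\Theta^\vee(f)$.

So every stable virtual character kills $f-z_\tau*h$. By (R4), the regular stable orbital integrals of $f-z_\tau*h$ vanish. Its stable orbital integrals at all semisimple elements then vanish too, since these are stable distributions [K1, §3]. This proves Theorem 1. ∎

## 8. Proof of Theorem 2, and examples

Fourier inversion on $\mathfrak K(I_0/\mathbb Q)$, as in [K2, (4.2)], rewrites the right side of (1) as

$$\operatorname{Tam}(\mathbf G)\sum_{\gamma_0}\sum_\kappa\sum_{(\gamma,\delta)}\langle\alpha(\gamma_0;\gamma,\delta),\kappa\rangle\,e(\gamma,\delta)\,\frac{O_\gamma(f^p)\,TO_{\delta\sigma}(\phi_{\tau,h})\operatorname{tr}\xi(\gamma_0)}{\operatorname{vol}(A_{\mathbf G}(\mathbb R)^\circ\backslash I_\infty(\mathbb R))}.$$

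Here $e(\gamma,\delta)$ is the product of the Kottwitz signs at all places. The condition on the Kottwitz invariant of $\delta$ holds automatically on the support of $\phi_{\tau,h}$.

For fixed $(\gamma_0,\kappa)$, the inner sum factors into a sum over $\gamma$ and a sum over $\delta$. The first is the $\kappa$-orbital integral of $f^p$. For $\kappa=1$, the second is $SO_{\gamma_0}(z_\tau*h)$ by Theorem 1.

So the terms with $\kappa=1$ add up to $ST_\xi((z_\tau*h)f^p)$. The other terms vanish if $f^p$ is stabilizing. ∎

**Kottwitz's simple Shimura varieties.** For the varieties of [K3], all groups $\mathfrak K(I_0/\mathbb Q)$ are trivial. Moreover $ST_\xi(f)=\sum a(\pi_f)\operatorname{tr}\pi_f(f)$, with Kottwitz's integers $a(\pi_f)$. Traces of elements of positive degree determine a virtual $W_E$-representation. Theorem 2 therefore gives

$$H^*_\xi=\sum_{\pi_f}a(\pi_f)\;\pi_f\boxtimes(r_{-\mu}\circ\varphi_{\pi_p})\,|\cdot|^{-d/2}$$

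as virtual representations of $\mathbf G(\mathbb Z_p)\times\mathbf G(\mathbb A_f^p)\times W_E$. This holds at every odd prime allowed in [S]. In [SS] it is proved at split primes.

**Siegel modular varieties.** Let $\mathbf G=\mathrm{GSp}_{2g}$. At one prime $q\ne p$, let the component of $f^p$ be an Euler–Poincaré function, restricted to the elements with unit multiplier.

By [K1], its signed orbital integrals vanish on non-elliptic classes and are constant on each elliptic stable class. If $\gamma_0$ is elliptic at $q$, then $\mathfrak K(I_0/\mathbb Q)$ injects into the dual of $H^1(\mathbb Q_q,I_0)$. So $f^p$ is stabilizing.

By [LS] and Theorem 2, for every genus $g$, every odd $p$, every $h$, and all sufficiently large $r$,

$$\operatorname{tr}(\tau\times hf^p\mid H^*_{c,\xi})=ST_\xi\big((z_\tau*h)f^p\big).$$
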